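\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Del Pezzo surfaces in characteristics two and three]{Points of order $p$ and the unirationality\\ of del Pezzo surfaces of degree one\\ in characteristics two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A classical problem, going back to Segre and Manin, asks whether a geometrically rational surface with a rational point is unirational over its field of definition. The hardest case is that of del Pezzo surfaces of degree one. Our purpose here is to solve the problem for all such surfaces over perfect fields of characteristic two, apart from an explicit family of codimension two, and to prove a similar result in characteristic three. The parametrizations come from the points of order $p$ on the anticanonical curves of the surface, which in these two characteristics sweep out a curve of genus zero.

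We begin with the statements. A del Pezzo surface of degree one over a field $k$ is a smooth surface $X$ in the weighted projective space $\P(1,1,2,3)$ with equation
\begin{equation}\label{eq:W}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,
\end{equation}
where $a_i\in k[u_0,u_1]$ is homogeneous of degree $i$ (see \cite[III.3.5]{KollarBook}). The curves on which $(u_0:u_1)$ is constant make up the anticanonical pencil. In positive characteristic we call $X$ \emph{ordinary} if the general member of this pencil is an ordinary elliptic curve. A variety is \emph{unirational over $k$} if it admits a dominant rational map, defined over $k$, from a projective space. The map need not be separable.

\begin{thm}\label{thm:two}
Every ordinary del Pezzo surface of degree one over a perfect field $k$ of characteristic $2$ is unirational over $k$.
\end{thm}

In terms of \eqref{eq:W}, the hypothesis is just that the linear form $a_1$ is not zero. Nothing is assumed about the Galois action on the $240$ lines, about rational points, or about the size of $k$. Thus the theorem applies over $\F_2$. It also applies to the generic surface, whose coefficients are indeterminates, over the perfect closure of the field they generate.

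In characteristic three the role of $a_1$ is taken by a binary quadratic form.

\begin{thm}\label{thm:three}
Let $X$ be a del Pezzo surface of degree one over a perfect field $k$ of characteristic $3$. If the quadratic form $a_1^2+a_2$ represents $1$ over $k$, then $X$ is unirational over $k$. In particular, this holds whenever $k$ is finite and $a_1^2+a_2$ has non-zero discriminant.
\end{thm}

Together with known results in higher degree, Theorem~\ref{thm:two} gives the following.

\begin{thm}\label{thm:finite}
Let $Y$ be a smooth, projective, geometrically rational surface over a finite field $k$ of characteristic $2$. Then $Y$ is unirational over $k$, except possibly when it is birational to a surface \eqref{eq:W} of Picard rank one with $a_1=0$.
\end{thm}

Since the ground field may be the perfect closure of a function field, there are also consequences in higher dimension.

\begin{thm}\label{thm:higher}
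Let $k$ be an algebraically closed field of characteristic $p\in\{2,3\}$.
\begin{enumerate}
\item Let $V\to B$ be a dominant morphism of varieties over $k$ whose generic fiber is a del Pezzo surface of degree one. If $p=2$, suppose that $B$ is unirational and the generic fiber is ordinary. If $p=3$, suppose that $B=\P^1$ and that the form $a_1^2+a_2$ of the generic fiber has non-zero discriminant. Then $V$ is unirational.
\item Let $V\subset\P(1,\dots,1,2,3)$ be the hypersurface \eqref{eq:W}, where now $a_i$ is a form of degree $i$ in $u_0,\dots,u_n$ and $n\ge1$. If the discriminant of \eqref{eq:W} is not a $p$-th power, then $V$ is unirational. This is the case for a general such hypersurface.
\end{enumerate}
\end{thm}

For $n=2$ the smooth hypersurfaces in part (2) are the Fano threefolds of index two and degree one. As far as we know, their unirationality over $\C$ is an open question.

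\subsection{}
We recall what was known. Del Pezzo surfaces of degree at least three with a rational point are unirational; see \cite{Manin}, \cite{KollarCubic} and, for small fields, \cite{Knecht}. Over finite fields the same holds in degree two, by work of Salgado, Testa and V\'arilly-Alvarado \cite{STVA} completed by Festi and van Luijk \cite{FvL}. In degree one, Koll\'ar and Mella \cite{KM} treated surfaces with a conic bundle structure in characteristic different from two. No surface of degree one and Picard rank one was known to be unirational until the recent paper of Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP}. They give examples over $\Q$, $\F_5$ and $\C(t)$, including a countable set of surfaces over $\Q$ which is Zariski dense in moduli, and they treat all surfaces over $\R$. Theorem~\ref{thm:two} differs from these results in covering a fixed dense open subset of the space of equations over every perfect field of the given characteristic.

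Our construction builds on an idea of Salgado and van Luijk \cite{SvL}. In studying the density of rational points in characteristic prime to $6$, they consider curves $x=x(u_0,u_1)$, $y=y(u_0,u_1)$ in $\P(1,1,2,3)$ which meet $X$ five times at a given point $Q$, and they take the sixth point of intersection. In general such curves are parametrized by a curve of genus one. When $Q$ has order two or three on its anticanonical curve there is a rational family of them. This reflects the fact that the blow-up of $X$ at a torsion point carries a Halphen pencil, which has also been used in work on density \cite{Bulthuis}. What we add is that for $p=2,3$ the point $Q$ can itself be moved along a rational curve, namely a purely inseparable cover of the Igusa curve \cite{Igusa} of the pencil, and that the resulting two-parameter family of points is always dense in $X$. A different use of moving rational multisections in characteristic $p$, for supersingular K3 surfaces, appears in \cite{Zou}.

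\subsection{}
In Section~\ref{s:W} we state a proposition about Weierstrass equations from which all four theorems follow. Its proof occupies Sections~\ref{s:torsion} through \ref{s:three}, and the theorems are deduced in Section~\ref{s:proofs}. Section~\ref{s:remaining} lists the cases that we have not been able to treat.

\section{Weierstrass equations}\label{s:W}

\subsection{}\label{ss:notation}
From now on $k$ is a field of characteristic $p\in\{2,3\}$, not necessarily perfect. We usually put $u_0=1$ and $u_1=u$, so that
$$a_i=a_{i0}+a_{i1}u+\cdots+a_{ii}u^i,$$
and we write
$$F=y^2+a_1xy+a_3y-x^3-a_2x^2-a_4x-a_6.$$
This polynomial is absolutely irreducible. We use the standard quantities \cite[III.1]{Silverman}
\begin{gather*}
b_2=a_1^2+4a_2,\qquad b_4=a_1a_3+2a_4,\qquad b_6=a_3^2+4a_6,\\
b_8=b_2a_6-a_1a_3a_4+a_2a_3^2-a_4^2,\\
\Delta=-b_2^2b_8-8b_4^3-27b_6^2+9b_2b_4b_6 .
\end{gather*}
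The discriminant $\Delta$ is a form of degree $12$. Reducing its expression modulo $p$ gives
\begin{align}
\Delta&=a_1^6a_6+a_1^5a_3a_4+a_1^4a_2a_3^2+a_1^4a_4^2+a_1^3a_3^3+a_3^4&&(p=2),\label{eq:D2}\\
\Delta&=-b_2^2b_8+b_4^3&&(p=3).\label{eq:D3}
\end{align}
We write $\Delta'$ for $d\Delta/du$. Since $p$ divides $12$, we have $\Delta'=0$ if and only if the form $\Delta$ is a $p$-th power over $\overline k$.

The Hasse invariant $H$ and the $p$-division polynomial $\psi$ are
\begin{align*}
H&=a_1,&\psi&=a_1x+a_3&&(p=2),\\
H&=b_2,&\psi&=b_2x^3+b_8&&(p=3).
\end{align*}
Thus $H$ is a form of degree $p-1$, and a smooth member of the pencil is ordinary exactly when $H$ does not vanish on it. On such a member, $\psi$ cuts out the points of order $p$.

\subsection{}\label{ss:admissible}
By an \emph{admissible change of coordinates} over an extension $K$ of $k$ we mean a composite of substitutions
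$$u\mapsto u+c,\qquad x\mapsto x+\rho(u),\qquad y\mapsto y+\sigma(u)x+\tau(u),$$
where $c\in K$ and $\rho,\sigma,\tau\in K[u]$ have degrees at most $2$, $1$ and $3$ respectively. These preserve the shape of $F$ and the bounds $\deg a_i\le i$. By the transformation rules in \cite[III.1]{Silverman}, they do not change $H$, $\Delta$ or $\psi$, regarded as functions on the surface.

The following is our main result. It does not require the surface to be smooth.

\begin{prop}\label{prop:main}
Suppose that $\Delta'\ne0$ and that the binary form $H$ represents $1$ over $k$. Then the surface $F=0$ admits a dominant rational map from $\P^2$ defined over $k^{1/p}$.
\end{prop}

For del Pezzo surfaces the first hypothesis follows from the second:

\begin{lemma}\label{lemma:disc}
If the surface \eqref{eq:W} is smooth and $H\neq0$, then $\Delta$ has a simple zero in $\P^1(\overline k)$. In particular $\Delta'\ne0$.
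\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. If $p=3$ we complete the square, so that $a_1=a_3=0$. Take a zero of $\Delta$, move it to $u=0$, and translate the singular point of the fiber to $x=y=0$. Then $u$ divides $a_3$, $a_4$ and $a_6$. Since the surface is smooth at the origin, $\ord a_6=1$, where $\ord$ is the order of vanishing at $u=0$. The formulas of Subsection~\ref{ss:notation} give
$$\Delta\equiv-b_2^3a_6\pmod{u^2}.$$
As $b_2=H^2$ for $p=2$ and $b_2=H$ for $p=3$, the zero is simple unless it is also a zero of $H$. So it suffices to show that the zeros of $H$ account for fewer than $12$ zeros of $\Delta$, counted with multiplicity. Suppose then that $H$ vanishes at $u=0$.

Let $p=2$, so that $\ord a_1=1$. If $\ord a_3=1$, then \eqref{eq:D2} gives $\ord\Delta=4$. Otherwise
$$\Delta\equiv a_1^6a_6+(a_1^2a_4)^2\pmod{u^8},$$
and the coefficient of $u^7$ on the right is not zero. In either case $\Delta$ vanishes to order at most $7$ at the unique zero of $H$.

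Let $p=3$, so that $H=a_2$ and $\Delta=-a_2^3a_6+a_2^2a_4^2-a_4^3$. Put $m=\ord a_2\ge1$ and $n=\ord a_4$. The three terms have orders $3m+1$, $2m+2n$ and $3n$. If $n\le m$ the last of these is strictly the smallest, and if $n>m$ the first is. Hence $\ord\Delta\le3m+1$. Since $H$ has degree $2$, its zeros account for at most $8$ zeros of $\Delta$.
\end{proof}

In particular, a del Pezzo surface of degree one is ordinary if and only if $H\ne0$.

\section{Points of order $p$}\label{s:torsion}
In this section and the next two we assume the hypotheses of Proposition~\ref{prop:main}. Let $k'=k^{1/p}$, let $s$ and $z$ be indeterminates, and put $K=k'(s)$. Let $S$ be the affine surface $F=0$ over $k'$.

\begin{lemma}\label{lemma:Q}
There is a point $Q\in S(K)$ such that $u(Q)$ is transcendental over $k'$ and $\psi(Q)=0$. If $p=3$ we may also arrange that $\partial F/\partial y$ is non-zero at $Q$.
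\end{lemma}

\begin{proof}
We use the fact that every element of $k(s^p)$ is a $p$-th power in $K$.

If $p=2$, put $u=s^2$ and $x=a_3(u)/a_1(u)$. Then $\psi=0$, and the equation $F=0$ reads $y^2=x^3+a_2x^2+a_4x+a_6$. The right hand side lies in $k(s^2)$, so there is a solution $y\in K$.

If $p=3$ we may assume that $a_1=a_3=0$. Then $H=a_2$ and
$$\psi=a_2x^3+a_2a_6-a_4^2.$$
The affine conic $H(u_0,u_1)=1$ is smooth and has a $k$-point, so its component through that point is a rational curve over $k$. This component is not a line through the origin. Parametrize it, using $s^3$ as the parameter, and put $u=u_1/u_0$ and $w=1/u_0$. We obtain $u,w\in k(s^3)$ with $u$ non-constant and $w^2=a_2(u)$. Now define $x,y\in K$ by
$$x^3=a_4^2/a_2-a_6,\qquad y=w\,(x-a_4/a_2).$$
Then $\psi=0$ and
$$y^2=a_2x^2+a_4x+a_4^2/a_2=x^3+a_2x^2+a_4x+a_6 .$$
Finally, $(x-a_4/a_2)^3=\Delta/a_2^3\ne0$, and so $\partial F/\partial y=2y\neq0$.
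\end{proof}

We fix such a point $Q$. Because $u(Q)$ is transcendental, neither $\Delta$ nor $\Delta'$ vanishes at $u(Q)$.

\subsection{}
For $f\in K(z)$ we write $\deg f$ for the degree in $z$ of the numerator minus that of the denominator. Thus $f$ vanishes at $z=\infty$ exactly when $\deg f<0$. The next lemma reduces the proof of dominance to a computation of such degrees.

\begin{lemma}\label{lemma:dominant}
Let $P\in S(K(z))$ be a point whose coordinates are regular at $z=\infty$ and which specializes there to $Q$. If $\psi(P)\neq0$, then $(s,z)\mapsto P$ is a dominant rational map from $\P^2$ to $S$, defined over $k'$.
\end{lemma}

\begin{proof}
The coordinate ring $k'[S]$ is a domain of dimension $2$. Let $\p$ and $\q$ be the kernels of evaluation at $P$ and at $Q$. Then $\p\subset\q$ because $P$ specializes to $Q$. The inclusion is strict because $\psi$ lies in $\q$ and not in $\p$. The prime $\q$ is not maximal because $u(Q)$ is transcendental over $k'$. Therefore $\p=0$.
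\end{proof}

It remains to construct $P$. In doing so we are free to make admissible changes of coordinates over $K$. We continue to write $a_{ij}$ for the resulting coefficients, which now lie in $K$.

\section{Proof of Proposition~\ref{prop:main} in characteristic two}\label{s:two}

\subsection{}
Translate $Q$ to $u=x=y=0$. Then $a_{60}=0$, and $a_{30}=\psi(Q)=0$. The fiber $u=0$ is smooth, so $a_{40}\ne0$. After the substitution $x\mapsto x+(a_{61}/a_{40})u$ we have
$$a_{30}=a_{60}=a_{61}=0.$$
By \eqref{eq:D2}, $\Delta\equiv a_1^5a_3a_4+(a_1^2a_4)^2\pmod{u^2}$. Hence $\Delta'(0)=a_{10}^5a_{31}a_{40}$, and we conclude that
\begin{equation}\label{eq:nonzero2}
a_{10}\,a_{31}\,a_{40}\neq0.
\end{equation}

\subsection{}
Consider the curves
\begin{equation}\label{eq:curve2}
x=\lambda u^2,\qquad y=uq,\qquad q=z+\mu u+\nu u^2 .
\end{equation}
On such a curve $F=u^2(q^2+hq+g)$, where
$$h=\lambda ua_1+a_3/u,\qquad g=\lambda^3u^4+\lambda^2u^2a_2+\lambda a_4+a_6/u^2 .$$
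These are polynomials $h=\sum_{i=0}^2h_iu^i$ and $g=\sum_{i=0}^4g_iu^i$, with
$$h_0=a_{31},\qquad h_1=a_{10}\lambda+a_{32},\qquad h_2=a_{11}\lambda+a_{33},\qquad g_0=a_{40}\lambda+a_{62}.$$
The coefficients $g_1,g_2,g_3,g_4$ are polynomials in $\lambda$ of degrees at most $1,2,2,3$ respectively.

In view of \eqref{eq:nonzero2}, the coefficients of $1$, $u$ and $u^2$ in $q^2+hq+g$ vanish if we define $\lambda,\mu,\nu\in K[z]$ successively by
\begin{align*}
\lambda&=(z^2+a_{31}z+a_{62})/a_{40},\\
\mu&=(h_1z+g_1)/a_{31},\\
\nu&=(\mu^2+h_1\mu+h_2z+g_2)/a_{31}.
\end{align*}
With these choices $F=u^5(A+Bu)$ on the curve, where
$$A=h_1\nu+h_2\mu+g_3,\qquad B=\nu^2+h_2\nu+g_4 .$$

\subsection{}
We now compute degrees in $z$. Clearly $\deg\lambda=2$. Since $a_{10}\ne0$ we have $\deg h_1=2$, while $\deg h_2\le2$ and $g_1,g_2,g_3,g_4$ have degrees at most $2,4,4,6$. So in each of the formulas for $\mu$, $\nu$, $A$ and $B$ the first term has larger degree than the others, and
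$$\deg\mu=3,\qquad\deg\nu=6,\qquad\deg A=8,\qquad\deg B=12.$$

Let $P\in S(K(z))$ be the point of \eqref{eq:curve2} with $u=A/B$. Then
$$\deg u(P)=-4,\qquad\deg x(P)=-6,\qquad\deg y(P)=-3,$$
so $P$ specializes to $Q$ at $z=\infty$. In $\psi(P)=a_1x+a_3$ the first term has degree $-6$. The second has degree $-4$, because $a_{30}=0$ and $a_{31}\neq0$. Hence $\psi(P)\ne0$, and Lemma~\ref{lemma:dominant} proves Proposition~\ref{prop:main} for $p=2$. \qed

\section{Proof of Proposition~\ref{prop:main} in characteristic three}\label{s:three}

\subsection{}
Again translate $Q$ to the origin. Then $a_{60}=0$, and $a_{30}\ne0$ by Lemma~\ref{lemma:Q}. The substitution $y\mapsto y+\tau$ replaces $a_6$ with $a_6-a_3\tau-\tau^2$, so a suitable $\tau=\tau_1u+\tau_2u^2$ makes $a_6$ divisible by $u^3$. The substitution $y\mapsto y+\sigma x$ fixes $a_3$ and $a_6$ and replaces $a_4$ with $a_4-a_3\sigma$, so a suitable $\sigma=\sigma_0+\sigma_1u$ then makes $a_4$ divisible by $u^2$.

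We now have $b_8\equiv a_2a_3^2\pmod{u^2}$. Since $b_8(0)=\psi(Q)=0$, it follows that $a_{20}=0$. Thus
$$u\mid a_2,\qquad u^2\mid a_4,\qquad u^3\mid a_6 .$$
By \eqref{eq:D3}, $\Delta'(0)=-a_{10}^4a_{21}a_{30}^2$, and so
\begin{equation}\label{eq:nonzero3}
a_{10}\,a_{21}\,a_{30}\neq0 .
\end{equation}

\subsection{}
Consider the curves
\begin{equation}\label{eq:curve3}
x=u\xi,\qquad y=\lambda u^3,\qquad \xi=z+\mu u .
\end{equation}
On such a curve
$$-F/u^3=\xi^3+(a_2/u)\xi^2+(a_4/u^2)\xi+a_6/u^3-\lambda a_3-\lambda a_1u\xi-\lambda^2u^3,$$
a polynomial of degree at most $3$ in $u$. Note that $\xi^3=z^3+\mu^3u^3$. The coefficients of $1$ and $u$ vanish if we define $\lambda,\mu\in K(z)$ by
\begin{align*}
\lambda&=\frac{z^3+a_{21}z^2+a_{42}z+a_{63}}{a_{30}},\\
\mu&=\frac{(a_{10}z+a_{31})\lambda-a_{22}z^2-a_{43}z-a_{64}}{2a_{21}z+a_{42}}.
\end{align*}
The denominators are non-zero by \eqref{eq:nonzero3}. With these choices $F=-u^5(A+Bu)$ on the curve, where
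\begin{align*}
A&=a_{21}\mu^2-a_{10}\lambda\mu+(2a_{22}z+a_{43})\mu-(a_{11}z+a_{32})\lambda+a_{44}z+a_{65},\\
B&=\mu^3+a_{22}\mu^2-a_{11}\lambda\mu-\lambda^2+a_{44}\mu-a_{33}\lambda+a_{66}.
\end{align*}

\subsection{}
By \eqref{eq:nonzero3}, $\deg\lambda=\deg\mu=3$. The formula for $\mu$ also shows that
$$\deg(2a_{21}\mu-a_{10}\lambda)\le2.$$
It follows that $A+a_{21}\mu^2$ has degree at most $5$, and $B-\mu^3$ visibly has degree at most $6$. Therefore
$$\deg A=6,\qquad\deg B=9.$$

Let $P\in S(K(z))$ be the point of \eqref{eq:curve3} with $u=-A/B$. Then
$$\deg u(P)=-3,\qquad\deg x(P)=-2,\qquad\deg y(P)=-6,$$
so $P$ specializes to $Q$ at $z=\infty$. In $\psi(P)=b_2x^3+b_8$ the first term has degree $-6$. The second has degree $-3$, because $b_8\equiv a_{21}a_{30}^2u\pmod{u^2}$. Hence $\psi(P)\neq0$, and Lemma~\ref{lemma:dominant} finishes the proof of Proposition~\ref{prop:main}. \qed

\begin{rem}
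The two computations have a common geometric meaning. On the blow-up of the surface at $Q$, the curves $x=\lambda u^2$ (for $p=2$) or $y=\lambda u^3$ (for $p=3$) form a Halphen pencil of index $p$. The exceptional curve $R$ is a rational multisection of degree $p$, with coordinate $z$. If $r$ is the generic point of $R$ and $D$ is the divisor cut out by $R$ on the member of the pencil through $r$, then $P$ is linearly equivalent to $2D-3r$ for $p=2$ and to $D-2r$ for $p=3$. So $P$ traces the image of a rational multisection under a multiplication map, a familiar source of rational curves on genus one fibrations (compare \cite{BT}). The hypothesis $\Delta'\neq0$ ensures that $R$ is separable over the $\lambda$-line.
\end{rem}

\section{Proofs of Theorems~\ref{thm:two} through \ref{thm:higher}}\label{s:proofs}

\subsection{}
In Theorem~\ref{thm:two}, $H=a_1$ is a non-zero linear form, so it represents $1$. In Theorem~\ref{thm:three}, $H=a_1^2+a_2$ represents $1$ by hypothesis. In both cases $\Delta'\ne0$ by Lemma~\ref{lemma:disc}, and $k^{1/p}=k$. So Proposition~\ref{prop:main} shows that $X$ is unirational over $k$. The last assertion of Theorem~\ref{thm:three} holds because a non-degenerate binary quadratic form over a finite field of odd order represents every non-zero element. \qed

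\subsection{}
We turn to Theorem~\ref{thm:finite}. By Iskovskikh's classification \cite[Theorem~1]{Iskovskikh}, $Y$ is birational over $k$ either to a del Pezzo surface of Picard rank one or to a surface fibered over a smooth curve of genus zero with generic fiber a smooth conic.

Every del Pezzo surface of degree at least two over a finite field is unirational; see \cite[Theorem~1.1]{FvL} for degree two and the introduction of that paper for higher degrees. In degree one with $a_1\neq0$ we apply Theorem~\ref{thm:two}.

In the conic bundle case the base is $\P^1$, since $k$ is finite. The generic fiber is given by a ternary quadratic form over $k(t)$. Its polar form is alternating, and so vanishes identically on some plane. On that plane the quadratic form has the shape $\alpha v^2+\beta w^2$, which has a non-trivial zero over $k(t)^{1/2}=k(t^{1/2})$. The conic is therefore rational over $k(t^{1/2})$, and $Y$ is unirational over $k$. \qed

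\subsection{}
For part (1) of Theorem~\ref{thm:higher}, embed $k(B)$ in a purely transcendental extension $L=k(t_1,\dots,t_m)$. The Hasse invariant of the generic fiber represents $1$ over $k(B)$. This is clear for $p=2$. For $p=3$, the non-degenerate form $H(u_0,u_1)-w^2$ is isotropic by Tsen's theorem, and this implies that $H$ represents $1$. By Lemma~\ref{lemma:disc} and Proposition~\ref{prop:main}, applied over $L$, the field $k(V)$ embeds in
$$L^{1/p}(s,z)=k(t_1^{1/p},\dots,t_m^{1/p},s,z).$$
Thus $V$ is unirational.

For part (2), first note that $H\ne0$, since otherwise \eqref{eq:D2} or \eqref{eq:D3} would exhibit $\Delta$ as a $p$-th power. The affine hypersurface $H(u_0,\dots,u_n)=1$ has degree at most two, so each of its components is rational. It meets every line through the origin in a finite set, so each component dominates $\P^n$. Let $o$ be the generic point of a component, let $v=(v_0,\dots,v_n)$ be a vector of new indeterminates, and put $L=k(o,v)$. This is a purely transcendental extension of $k$.

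Consider the Weierstrass equation over $L$ with coefficients $a_i(o+uv)$. Its Hasse invariant takes the value $1$ at $u=0$. The derivative of its discriminant at $u=0$ is
$$\sum_{j=0}^n v_j\,\frac{\partial\Delta}{\partial u_j}(o).$$
This is non-zero, because the partial derivatives are forms which are not all zero and $o$ lies over the generic point of $\P^n$. By Proposition~\ref{prop:main}, the function field of this surface embeds in $L^{1/p}(s,z)$, which is purely transcendental over $k$. The generic point of the surface maps to the generic point of $V$, since it lies over the generic point of $\P^n$ and is generic in its fiber. So $V$ is unirational.

Finally, the condition that $\Delta$ not be a $p$-th power is open. It is satisfied by $y^2+u_0xy=x^3+u_0^5u_1$, for which $\Delta=-u_0^{11}u_1$, and hence by the general equation. \qed

\section{A remark on the remaining cases}\label{s:remaining}
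We have not settled the problem for every del Pezzo surface of degree one in characteristics two and three. For $p=2$ our results omit the surfaces with $a_1=0$. These form a subset of codimension two in the space of equations, and their smooth anticanonical curves have no points of order two. For $p=3$ we omit the surfaces on which $H$ does not represent $1$. Over a finite field, this means that $H$ is zero or is a non-square constant times the square of a linear form. Over an imperfect field we obtain a parametrization only after passing to $k^{1/p}$.

The argument does not extend to general surfaces in larger characteristic. The curve of points of order $p$ is a purely inseparable cover of the plane curve $w^{p-1}=H(u_0,u_1)$. When the Hasse invariant has distinct roots, this curve has genus $(p-2)(p-3)/2$, which is zero only for $p=2$ and $p=3$.

\begin{thebibliography}{CLOP}

\bibitem[BT]{BT}
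F.~Bogomolov and Yu.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. \textbf{4} (2000).

\bibitem[Bu]{Bulthuis}
J.~Bulthuis, \emph{Rational points on del Pezzo surfaces of degree one}, Master's thesis, Universiteit Leiden, 2018.

\bibitem[CLOP]{CLOP}
I.~Cheltsov, K.~Loginov, D.~Orlov and Yu.~Prokhorov, \emph{Unirational del Pezzo surfaces of degree one}, arXiv:2608.15435 (2026).

\bibitem[FvL]{FvL}
D.~Festi and R.~van Luijk, \emph{Unirationality of del Pezzo surfaces of degree two over finite fields}, Bull. Lond. Math. Soc. \textbf{48} (2016); arXiv:1505.01145.

\bibitem[Ig]{Igusa}
J.~Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan \textbf{20} (1968).

\bibitem[Is]{Iskovskikh}
V.~A.~Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

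\bibitem[Kn]{Knecht}
A.~Knecht, \emph{Degree of unirationality for del Pezzo surfaces over finite fields}, J. Th\'eor. Nombres Bordeaux \textbf{27} (2015).

\bibitem[Ko1]{KollarBook}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ko2]{KollarCubic}
J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002).

\bibitem[KM]{KM}
J.~Koll\'ar and M.~Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. \textbf{139} (2017).

\bibitem[Ma]{Manin}
Yu.~I.~Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[STV]{STVA}
C.~Salgado, D.~Testa and A.~V\'arilly-Alvarado, \emph{On the unirationality of del Pezzo surfaces of degree two}, J. Lond. Math. Soc. (2) \textbf{90} (2014).

\bibitem[SvL]{SvL}
C.~Salgado and R.~van Luijk, \emph{Density of rational points on del Pezzo surfaces of degree one}, Adv. Math. \textbf{261} (2014).

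\bibitem[Si]{Silverman}
J.~H.~Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem[Zo]{Zou}
H.~Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115 (2026).

\end{thebibliography}
\end{document}
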